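# On the ferromagnetic phase of rotation-invariant quantum spin systems on the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-range quantum spin systems on $\mathbb Z^d$, $d\ge3$, which are invariant under rotations and time reversal and whose local ground states are fully polarised. We prove that every such system, in every spin, has long-range order and a spontaneous magnetisation at low temperature. Nothing is assumed about the signs of the matrix elements. In spin $1$ this gives order throughout the ferromagnetic region $J_1>\max(0,J_2)$ of the bilinear-biquadratic model, which Ryan studied on the complete graph. In any spin it shows that the ordered phase of the Heisenberg ferromagnet survives all small invariant finite-range perturbations.

The main tool is a measurement of the direction of the total spin in blocks. We show that the law of the outcomes is a perturbed classical $O(3)$ model, in a class which is preserved by a block spin transformation.

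## 1 Introduction

The Heisenberg model has no spontaneous magnetisation at positive temperature in dimensions 1 and 2 [16]. In higher dimensions, reflection positivity gives order for classical spins [11] and for quantum antiferromagnets [10], but it does not apply to the quantum ferromagnet.

Much of what is known about general ferromagnets comes from the complete graph [4, 5]. There Ryan [20] computed the free energy of a two-parameter family of orthogonal-invariant models, which in spin $1$ is the bilinear-biquadratic model. One purpose of such computations is to predict the behaviour on the lattice. On $\mathbb Z^d$, $d\ge3$, the spin $1$ model is expected to be ferromagnetic at low temperature whenever $J_1>\max(0,J_2)$; see Ueltschi [22].

For the Heisenberg model on $\mathbb Z^3$, Correggi, Giuliani and Seiringer [8] proved order up to distances $\beta^{5/4}$. Spontaneous magnetisation for all $d\ge3$ was proved recently by OpenAI [17], using Tóth's loop representation [21] and stable polynomials. Its sequels [18, 19] give Bloch's law and the law of the total spin in $d=3$. These results concern bilinear interactions with non-negative couplings, which in the spin $1$ diagram means the half-line $J_2=0$. A negative biquadratic coupling or an antiferromagnetic second-neighbour coupling, however weak, gives some loop configurations negative weight. To our knowledge it was not known whether the ordered phase survives.

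We prove order for every invariant ferromagnet which is frustration-free, in the sense of (F2) below. The proof uses no loop representation. It has a quantum step, which passes to classical block spins, and a classical step, which is iterated.

The classical step belongs to the renormalisation method of Gawędzki and Kupiainen [12] and Brydges and Yau [7]. Low-temperature order for classical $N$-vector models was obtained by such methods by Balaban [2]. Defining large-field weights by Gaussian integration is an idea we take from Adams, Buchholz, Kotecký and Müller [1]. The quantum step uses spin coherent states [14], weighted norms in the manner of Davies [9], and Yarotsky's use of analyticity for relatively bounded perturbations [23]. A coherent state renormalisation programme for bosons is described in [3].

Section 2 defines the block spins and states the two steps as Propositions 2.2 and 2.3. Sections 3 and 4 deduce our theorems from them. The propositions are proved in Sections 5 and 6, with three operator estimates left to the appendix.

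### 1.1 Models and results

Fix $d\ge3$, $S\in\{\frac12,1,\frac32,\dots\}$ and a cube $X_0=\{0,\dots,r_0\}^d$ with $r_0\ge1$. Each site carries spin operators $\mathbf S_x=(S^1_x,S^2_x,S^3_x)$ on $\mathbb C^{2S+1}$. Let $h$ be a Hermitian operator on the spins of $X_0$ such that:

**(F1)** $h$ commutes with $\sum_{x\in X_0}\mathbf S_x$ and is a real matrix in the standard basis. Equivalently, $h$ is invariant under rotations and time reversal.

**(F2)** $h\ge0$, and its kernel is the subspace of maximal total spin.

Let $\mathbb T$ be a torus whose side is a power of two. Put
$$H=\sum_Xh_X,\qquad \mathbf M=\sum_{x\in\mathbb T}\mathbf S_x,$$
where $X$ runs over the translates of $X_0$. Write $\langle\cdot\rangle$ for the Gibbs state at inverse temperature $\beta$.

**Theorem 1.1.** *Assume (F1) and (F2). There are $\beta_0<\infty$ and $c>0$ such that for all $\beta\ge\beta_0$,*
$$\liminf_{|\mathbb T|\to\infty}\frac{\langle\mathbf M\cdot\mathbf M\rangle}{|\mathbb T|^2}\ge S^2-\beta^{-c}.$$

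Our second result concerns the infinite system. Let $m(\beta)$ be the right derivative at $t=0$ of
$$\lim_{|\mathbb T|\to\infty}\frac1{\beta|\mathbb T|}\log\operatorname{Tr}e^{-\beta(H-tM^3)}.$$

**Theorem 1.2.** *Assume (F1) and (F2). There is $c>0$ such that $m(\beta)\ge S-\beta^{-c}$ for all large $\beta$. For each unit vector $e$ there is a translation-invariant KMS state in which $\mathbf S_0$ has mean $m(\beta)e$.*

### 1.2 Phase diagram for spin 1

Consider the nearest-neighbour Hamiltonian
$$H=-\sum_{\{x,y\}}\big(J_1\,\mathbf S_x\cdot\mathbf S_y+J_2(\mathbf S_x\cdot\mathbf S_y)^2\big).\tag{1.1}$$

**Theorem 1.3.** *Let $S=1$, $d\ge3$ and $J_1>\max(0,J_2)$. Then the conclusions of Theorems 1.1 and 1.2 hold for (1.1).*

This is the whole of the open region labelled ferromagnetic in the ground state diagrams of [20, 22]. Outside its closure the polarised states are not ground states. We do not treat its boundary or the other phases.

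### 1.3 General spins

**Theorem 1.4.** *For all $d\ge3$, $S$ and $r_0$ there is $\varepsilon_0>0$ such that the conclusions of Theorems 1.1 and 1.2 hold for*
$$H=-\sum_{\{x,y\}}\mathbf S_x\cdot\mathbf S_y+\sum_X\Phi_X$$
*whenever $\Phi$ satisfies (F1) and $\|\Phi\|\le\varepsilon_0$.*

Examples are weak further-neighbour, biquadratic and ring exchange interactions of either sign. Our exponent $c$ is far from the value $d/2$ predicted by spin wave theory.

## 2 Block spins

Constants $C,c$ may depend on $d$, $S$ and $h$. All tilings are the standard dyadic ones.

### 2.1 Measuring the blocks

Put $p_{xy}=S^2-\mathbf S_x\cdot\mathbf S_y\ge0$ for $x\ne y$. For a path of $j$ edges $e$ from $x$ to $y$, one has $p_{xy}\le2j\sum_ep_e$ [8, proof of Proposition 5.2]. By (F2), $h_X$ is comparable to the sum of $p_e$ over the edges of $X$.

For a cube $Q$ of side $s>r_0$, let $H_Q=\sum_{X\subset Q}h_X$, and write the total spin of $Q$ as $S|Q|-k_Q$. Summing over coordinate paths gives
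$$Sk_Q\le\frac{k_Q(2S|Q|+1-k_Q)}{|Q|}=\frac1{|Q|}\sum_{x\ne y\in Q}p_{xy}=:\mathcal N_Q\le Cs^2H_Q.\tag{2.1}$$

Tile $\mathbb T$ by blocks $B$ of side $R$, and let $J=SR^d$. For $n\in S^2$, let $\Pi_k(n)$ project on the vectors of a block for which both the total spin and $n\cdot\mathbf S_B$ equal $J-k$. By Schur's lemma,
$$\sum_k\int(2J-2k+1)\Pi_k(n)\frac{dn}{4\pi}=1.$$
Applying this measurement to every block in the Gibbs state gives random unit vectors $n=(n_B)$.

### 2.2 Polymer densities

A *form* is a real quadratic form on scalar fields, applied to vector fields componentwise. A *gradient form* has the constants in its kernel. It is then a unique linear combination of the terms $|n_x-n_y|^2$. Inverses of gradient forms are taken on fields of mean zero.

**Definition 2.1.** Fix constants $M,p_1,p_2,p_3$. A probability density $\varrho$ for unit spins on a dyadic torus belongs to $\mathcal C(\Lambda,\kappa,\lambda)$ if
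$$\varrho(n)\propto e^{-\gamma A(n)/2}\sum_{\{\alpha\}\text{ compatible}}\ \prod_\alpha K_\alpha(n)$$
and the following hold.

1. The parameters satisfy $\Lambda^{p_2}\le\gamma\le\Lambda^{p_3}$ and $1\le\xi\le r\le\min(\xi e^{\sqrt{\log\Lambda}},\Lambda^{p_1})$, with $r$ a power of two. The cubes of side $r$ are called *cells*.
2. $A$ is a translation-invariant gradient form of range at most $r$. For $k\in[-\pi,\pi]^d\setminus\{0\}$ in the dual torus,
$$\lambda^{-1}\le\hat A(k)(1+\xi^{-2}|k|^{-2})\le\lambda.$$
3. There are finitely many *polymers* $\alpha$. Each has a support $Y_\alpha$, a connected union of $|Y_\alpha|$ cells (cells are connected if they touch). Its activity $K_\alpha$ is a real, measurable, $O(3)$-invariant function of the spins in $Y_\alpha$. Compatibility is a symmetric, irreflexive relation which holds whenever supports are disjoint. These data are invariant under translation by $2r\mathbb Z^d$.
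4. $|K_\alpha|\le w_\alpha e^{\gamma\mathcal R_\alpha/2}$, where $\mathcal R_\alpha\ge0$ is a gradient form in the spins of $Y_\alpha$. Every compatible family satisfies $\sum\mathcal R_\alpha\le(1-\kappa)A$.
5. With $s_\alpha=|Y_\alpha|+\operatorname{tr}(A^{-1}\mathcal R_\alpha)$, every cell $\Delta$ satisfies
$$\sum_{\alpha:Y_\alpha\supset\Delta}w_\alpha e^{Ms_\alpha}\le\epsilon:=\Lambda^{-2d-1}.$$

We call $w_\alpha$ the *weight* and $\mathcal R_\alpha$ the *regulator*. The activities may have either sign.

**Proposition 2.2.** *There are $\kappa_0,\lambda_0,p_1$ with the following property. For any $M,p_2$ and all large $p_3$, there is $c>0$ such that, for large $\beta$, one can choose $R$ so that the law of $(n_B)$ on every large torus belongs to $\mathcal C(\Lambda,\kappa_0,\lambda_0)$. Moreover $\Lambda$, $R$ and $\sqrt\beta/R$ are at least $\beta^c$.*

We now define the block spin transformation. For $u\in\mathbb R^3$ let
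$$z_t(u)=\frac t{2\pi}\int_{S^2}e^{-t|n-u|^2/2}dn=\frac{e^{-t(1-|u|)^2/2}-e^{-t(1+|u|)^2/2}}{|u|}.\tag{2.2}$$
For large $t$ we have $z_t\le1+C/t$. For $|u|\le1$ we also have $z_t(u)\ge\frac12e^{-t(1-|u|)^2/2}$.

Given a density in the class, let $L$ be the power of two in $[r\Lambda,2r\Lambda)$, and put
$$\xi'=\log\Lambda,\qquad b=(\xi/\xi'L)^2,\qquad\gamma'=\gamma bL^d.$$
For each block $B$ of side $L$, let $m_B$ be the mean of $n$ on $B$. Independently for each block, draw $n'_B\in S^2$ with density
$$\frac{\gamma'}{2\pi z_{\gamma'}(m_B)}e^{-\gamma'|n'_B-m_B|^2/2}.$$

**Proposition 2.3.** *Given $\kappa_0,\lambda_0,p_1$, let $M=100/\kappa_0$. Take $p_2$ large, $a=1/(4p_2)$, and then $p_3$ large. Suppose that $\Lambda$ is large, $\kappa\ge\kappa_0/2$, $\lambda\le2\lambda_0$, and the torus has side at least $\Lambda^{p_1+2}$. If the law of $n$ belongs to $\mathcal C(\Lambda,\kappa,\lambda)$, then the law of $n'$ belongs to*
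$$\mathcal C\big(\Lambda^{1+a},\ \kappa-C/\log^2\Lambda,\ \lambda+C/\log^2\Lambda\big).$$

## 3 Proof of Theorem 1.1

**Lemma 3.1.** *For a density in the class, with parameters as in Proposition 2.3, the expectation of $|n_x-n_y|^2$, averaged over edges, is at most $C\gamma^{-1}\log\gamma$.*

*Proof.* Let $V$ be the number of sites. By conditions 4 and 5, the polymer sum is at most $e^Ve^{(1-\kappa)\gamma A/2}$.

For a lower bound we use the Kotecký–Preiss criterion [13]. It says that if $\sum|K_{\alpha'}|e^{|Y_{\alpha'}|}\le|Y_\alpha|$ for each $\alpha$, where the sum is over $\alpha'$ incompatible with $\alpha$, then the logarithm of the polymer sum has modulus at most $\sum_\alpha|K_\alpha|e^{|Y_\alpha|}$.

Suppose that all spins are within $1/\gamma$ of the north pole. Then $\gamma A\le V$ and $\gamma\mathcal R_\alpha\le|Y_\alpha|$, so the criterion applies and the polymer sum is at least $e^{-V}$. These configurations have measure at least $(c\gamma^{-2})^V$. Hence $\mathbb Ee^{\kappa\gamma A/2}\le(C\gamma^2)^V$. Now use Jensen's inequality and $\hat A(k)\ge c|k|^2$. ∎

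Start from Proposition 2.2, and apply Proposition 2.3 until the side of the torus is less than $\Lambda^{p_1+2}$. Since $\log\Lambda$ grows geometrically, the total changes in $\kappa$ and $\lambda$ are small.

Let $\bar n^{(j)}$ be the spatial mean of the spins after $j$ steps. By Lemma 3.1 and the Poincaré inequality, the average of $\mathbb E(1-|m_B|^2)$ at step $j$ is at most $CL_j^2\gamma_j^{-1}\log\gamma_j\le\gamma_j^{-1/2}$. Given $n$, the mean of $|n'_B-m_B|^2$ is at most $C(1-|m_B|^2+1/\gamma')$. Therefore
$$\mathbb E|\bar n^{(j+1)}-\bar n^{(j)}|\le C\gamma_j^{-1/4}.$$
On the last torus the same argument gives $\mathbb E(1-|\bar n^{(j)}|^2)\le\gamma_j^{-1/2}$. Summing over $j$, we get $\mathbb E|\bar n^{(0)}|^2\ge1-\beta^{-c}$.

It remains to return to the quantum spins. We have
$$\sum_k\int n\,(2J-2k+1)\Pi_k(n)\frac{dn}{4\pi}=\frac{\mathbf S_B}{J-k_B+1}.$$
Each component of this operator differs from that of $\mathbf S_B/J$ by at most $(k_B+1)/J$.

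Since $\operatorname{Tr}e^{-\beta H}\ge1$, we have $\beta\langle H\rangle\le|\mathbb T|\log(2S+1)$. By (2.1), $\langle k_B\rangle/J\le CR^2/\beta$. So for $B\ne B'$,
$$\mathbb E\,n_B\cdot n_{B'}=J^{-2}\langle\mathbf S_B\cdot\mathbf S_{B'}\rangle+O(\beta^{-c}).$$
Averaging over $B$ and $B'$ proves the theorem. ∎

## 4 Proofs of Theorems 1.2, 1.3 and 1.4

*Proof of Theorem 1.2.* Let $\mathcal J$ be the total spin of $\mathbb T$. Given $\mathcal J$, the variable $M^3$ is uniform on $\{-\mathcal J,\dots,\mathcal J\}$. For $t>0$, Jensen's inequality therefore gives
$$\log\langle e^{\beta tM^3}\rangle\ge\beta t\langle\mathcal J\rangle-\log(2S|\mathbb T|+1).$$
Also $(S|\mathbb T|+1)\langle\mathcal J\rangle\ge\langle\mathbf M\cdot\mathbf M\rangle$. The bound on $m(\beta)$ now follows from Theorem 1.1.

A limit of translation-invariant equilibrium states as $t\downarrow0$ is a KMS state at $t=0$ [6, Section 6.2]. By convexity of the pressure its magnetisation is $m(\beta)e_3$. Rotating it gives the other directions. ∎

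*Proof of Theorem 1.3.* After adding a constant, the interaction on an edge has eigenvalues $0$, $2J_1$ and $3(J_1-J_2)$ on total spin $2$, $1$ and $0$. It is thus comparable to $p_e$. Let $h$ be $2^{1-d}$ times its sum over the edges of $\{0,1\}^d$. Then (F1) and (F2) hold. ∎

*Proof of Theorem 1.4.* Up to a constant, the Heisenberg Hamiltonian is $\sum_Xh^0_X$, where $h^0$ is a positive combination of the $p_e$ for the edges of $X_0$. The subspace of maximal spin is irreducible and occurs once, so $\Phi$ acts on it as a scalar $\phi$. If $2\|\Phi\|$ is less than the gap of $h^0$, then $h^0+\Phi-\phi$ satisfies (F1) and (F2). ∎

## 5 The classical step

In this section we prove Proposition 2.3. Here $o(1)$ refers to $\Lambda\to\infty$. Exponents written $O(1)$ depend only on $d$ and $p_1$, and we choose $p_2$ so that $\Lambda^{O(1)}\le\gamma^{1/1000}$. A quantity is *negligible* if it is smaller than every power of $1/\Lambda$.

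Let $r'$ be a power of two within a factor of two of $\xi'(r/\xi)\log^2\Lambda$. Then $r'=\Lambda^{o(1)}$. Since $d\ge3$, we have $\gamma\Lambda^{1/2}\le\gamma'\le\gamma L^d$. So the new parameters satisfy condition 1. From now on $\Delta$ denotes a new cell.

### 5.1 The Gaussian minimiser

Let $P$ be averaging over blocks, and regard $n'$ also as a field constant on blocks. Completing the square gives
$$q(n,n'):=A(n)+b\|n'-Pn\|^2=bL^dA_0(n')+\Gamma(n-\psi),$$
where $\Gamma=A+bP$ and $\psi=b\Gamma^{-1}n'$.

Split a field into frequencies below and above $1/\xi$. This shows that for disjoint cubes $Q$ of side $s\ge\xi$,
$$\sum_Q\sum_{x\in Q}|n_x-\bar n_Q|^2\le C(s/\xi)^2A(n).\tag{5.1}$$
In particular $b\|(1-P)n\|^2\le C\xi'^{-2}A(n)$, and so $b\le\Gamma\le C$.

Let $\hat Q$ be the symbol of the block average. Then
$$\frac1{\hat A_0(k')}=1+b\sum_{k:\,Lk\equiv k'}\frac{|\hat Q(k)|^2}{\hat A(k)},\qquad\sum_{k:\,Lk\equiv k'}|\hat Q(k)|^2=1.$$
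The term $k=k'/L$ has $|\hat Q|^2=1-O(|k'|^2)$ and $|\hat Q|\ge c$. All other terms have $b/\hat A\le C\xi'^{-2}$. Thus $A_0$ satisfies the bounds in condition 2 with $\xi'$ and $\lambda+C\xi'^{-2}$.

We have $A\psi=bA_0n'$ and $\sum_k|\hat Q(k)|\le C\log^dL$. It follows that
$$|\psi_x|\le C\log^dL\quad\text{when $n'$ is a plane wave of modulus one.}\tag{5.2}$$

We also need decay. If $\varphi$ is $t$-Lipschitz, then $s\mapsto e^{is\varphi}Ae^{-is\varphi}$ is entire of type $Crt$ and is bounded on the real line. Bernstein's inequality, applied to $A$ and to $P$, gives
$$\operatorname{Re}e^\varphi\Gamma e^{-\varphi}\ge\Gamma-C(r^2+bL^2)t^2\ge b/2\qquad\text{for }t=c\xi/(r\xi'L).$$
So the inverse of $\Gamma$, and of its restriction to any set of sites, has entries at most $2b^{-1}e^{-t|x-y|}$. These are negligible at distances $cr'L$.

### 5.2 Sampling the old spins

Colour the new cells by the parities of their coordinates. Order the old sites by the colour of their cell, and lexicographically within each cell. Completing squares from the last site backwards gives
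$$\Gamma(n-\psi)=\sum_xg_x|n_x-u_x|^2.$$
Here $u_x$ is the value at $x$ of the minimiser of $q$ over the spins from $x$ onwards. The number $1/g_x$ is the $(x,x)$ entry of the inverse of $\Gamma$ restricted to those sites.

Now redefine $u_x$ and $g_x$ using only those of these sites within distance $r'L/8$ of $x$. Give the remaining later spins the value of $n'$ at $x$. Let $A_1$ be $A_0$ with its terms of range greater than $r'/2$ removed. By the decay bound,
$$q=\bar q+\sum_\Delta e_\Delta,\qquad\bar q=bL^dA_1(n')+\sum_xg_x|n_x-u_x|^2,$$
where the $e_\Delta$ are local gradient forms with negligible coefficients. So $q$ and $\bar q$ agree up to a negligible relative error. Each $u_x$ is an affine combination of nearby $n'_B$ and of earlier spins, which lie in its own cell or in touching cells of lower colour.

Put $\nu=1-\gamma^{-1/2}$, and define
$$p_x(dn_x)=\nu\frac{\gamma g_x}{2\pi}e^{-\gamma g_x|n_x-u_x|^2/2}dn_x,\qquad v_\Delta=e^{-\gamma e_\Delta/2}\prod_{B\subset\Delta}z_{\gamma'}(m_B)^{-1}.$$
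By (2.2), $p_x$ has mass at most one. The density of $n'$ is proportional to
$$e^{-\gamma'A_1/2}\int\prod_xp_x\prod_\Delta v_\Delta\sum_{\{\alpha\}}\prod_\alpha K_\alpha.\tag{5.3}$$

We read $\prod p_x$ as a sampling procedure, with expectation $\mathbb E$. A cell is attempted once all touching cells of lower colour are complete. Its spins are drawn in order, and the attempt *stops at $x$* with the probability missing from $p_x$. The outcome in a cell depends only on $n'$ and on independent randomness within $2^d$ cells of it. We set $K_\alpha$ and $v_\Delta-1$ to zero if they involve an incomplete cell.

Let $\mathsf G$ be expectation for the scalar Gaussian field $(n,n')$ with precision $\bar q$, modulo constants. Let $\bar\psi$ be the conditional mean of $n$ given $n'$; it differs negligibly from $\psi$. For a form $\mathcal R(n,n')$ define
$$\mathcal R^\sharp(n')=\frac\gamma{\gamma'}\sup_n\Big[\mathcal R(n,n')-\sum_xg_x|n_x-u_x|^2\Big],$$
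where the supremum is over real fields.

**Lemma 5.1.** *Let $0\le\mathcal R\le(1-\kappa_1)\bar q$ with $\kappa_1\ge\kappa_0/3$. Let $\mathsf A$ be a set of sites which contains those on which $\mathcal R$ depends, and those on which $u_x$ depends for each $x\in\mathsf A$. Then*
$$\int\prod_{x\in\mathsf A}p_x\,e^{\gamma\mathcal R/2}\le\exp\Big(\kappa_1^{-1}\mathsf G\,\mathcal R(n-\bar\psi,0)+\gamma'\mathcal R^\sharp/2\Big).$$
*Moreover $0\le\mathcal R^\sharp\le(1-\kappa_1)A_1$ and $\gamma'\mathcal R^\sharp\le\kappa_1^{-1}\gamma\mathcal R(\bar\psi,n')$.*

*Proof.* Complete squares one site at a time in $\sum_{\mathsf A}g_x|n_x-u_x|^2-\mathcal R$. The new coefficients $\tilde g_x$ are at least $\kappa_1b/2$. By (2.2), each spin integrates to at most $2\pi/(\nu\gamma\tilde g_x)$.

The remaining constant is $\prod g_x/\tilde g_x=\det(1-T)^{-1}$, where $T$ is $\mathcal R(\cdot,0)$ relative to the conditional covariance. Since $0\le T\le1-\kappa_1$, this is at most $e^{\operatorname{tr}T/\kappa_1}$.

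The first bounds on $\mathcal R^\sharp$ follow from the definition. The last follows from
$$\mathcal R(\bar\psi+\zeta,n')\le\kappa_1^{-1}\mathcal R(\bar\psi,n')+(1-\kappa_1)^{-1}\mathcal R(\zeta,0).\qquad∎$$

By (5.2) and $d\ge3$, we have $\mathsf G\psi_x^2\le\Lambda^{o(1)}/(bL^d)$. Also $r^d/(bL^d)\le\Lambda^{-1+o(1)}$. Hence each old regulator satisfies
$$\mathsf G\mathcal R_\alpha(n-\bar\psi)\le2s_\alpha,\qquad\mathsf G\mathcal R_\alpha(\bar\psi)\le\Lambda^{-1+o(1)}|Y_\alpha|.\tag{5.4}$$

### 5.3 First-order terms

Call $\alpha$ *small* if $s_\alpha\le\log^2\Lambda$. Choose an old cell in each small polymer, consistently with translations. Write $\alpha\to\Delta$ if this cell lies in $\Delta$. Let $\Delta^*$ consist of the cells within distance $2^d+10$ of $\Delta$, and put
$$E_\Delta=\gamma'\sum_{B,B'\subset\Delta^*}|n'_B-n'_{B'}|^2.$$
We can choose $\delta=\Lambda^{-o(1)}$ so that
$$\delta\operatorname{tr}(A_1^{-1}E_\Delta/\gamma')\le1,\qquad\delta\sum_\Delta E_\Delta\le\gamma'A_1/\log^2\Lambda.$$

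Truncate the dependence of $\psi$ on differences of $n'$ at distance $r'/8$. Restrict the result to the cube of side $3r\log^2\Lambda$ centred at the chosen cell of $\alpha$, and subtract its mean. Call this field $\varphi_\alpha$, and put $\sigma_\alpha^2=\gamma\|\varphi_\alpha\|^2$. Then
$$\sigma_\alpha^2\le\Lambda^{-1+o(1)}E_\Delta,\qquad\sum_{\alpha\to\Delta}w_\alpha e^{Ms_\alpha}\sigma_\alpha^2\le\epsilon\Lambda^{o(1)}E_\Delta.\tag{5.5}$$
To see this, subtract a constant from $n'$ and set it to zero outside $\Delta^*$. The first bound follows from (5.2) and Plancherel's theorem. The second follows from (5.1) and $\gamma A(\psi)\le\gamma'A_0(n')$.

Let $\zeta$ be an $\mathbb R^2$-valued Gaussian field with covariance $(\gamma\Gamma)^{-1}$. Define $G_\alpha(\varphi)$ as the mean of $K_\alpha$ at the spins of the northern hemisphere with horizontal parts $\varphi+\zeta$. The integrand is set to zero unless $|\varphi+\zeta|\le\gamma^{-0.45}$ on $Y_\alpha$.

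Let $\Gamma_\alpha$ be the inverse of the covariance $\Gamma^{-1}$ restricted to $Y_\alpha$. Since $\Gamma_\alpha\le C$, a shift $\varphi$ has squared Cameron–Martin norm at most $C\gamma\|\varphi\|^2$. Differentiate the Gaussian density in $\varphi$, and use Hölder's inequality with exponent $1+\kappa/2$ on $K_\alpha$. This bounds the first four derivatives of $G_\alpha$ in the variable $\sqrt\gamma\varphi$, on the unit ball, by $Cw_\alpha e^{Ms_\alpha}$.

The function $G_\alpha$ is $O(2)$-invariant. Therefore, for $\gamma\|\varphi\|^2\le1$,
$$G_\alpha(\varphi)=k_\alpha+\gamma\mathfrak q_\alpha(\varphi)+O\big(w_\alpha e^{Ms_\alpha}\gamma^2\|\varphi\|^4\big),\tag{5.6}$$
where $\mathfrak q_\alpha$ is a scalar form applied componentwise. Define
$$V_\Delta=\sum_{\alpha\to\Delta}\big(k_\alpha+\gamma\mathfrak q_\alpha(\varphi_\alpha)\big),\qquad\gamma'A'=\gamma'A_1-2\gamma\sum_{\alpha\text{ small}}\mathfrak q_\alpha(\varphi_\alpha).$$
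The form $A'$ is a translation-invariant gradient form of range at most $r'$. By (5.5) it equals $A_1$ up to a relative error $\epsilon\Lambda^{o(1)}$.

**Lemma 5.2.** *We have*
$$|e^{-V_\Delta}-1|\le\epsilon\Lambda^{d+o(1)}e^{\delta E_\Delta/2},\qquad\Big|e^{-V_\Delta}-1+\sum_{\alpha\to\Delta}\mathbb EK_\alpha\Big|\le\epsilon\Lambda^{-1+o(1)}e^{\delta E_\Delta/2}.$$

*Proof.* A new cell contains $\Lambda^{d+o(1)}$ old cells, so $|V_\Delta|\le\epsilon\Lambda^{d+o(1)}(1+E_\Delta)$. This proves the first bound. It also shows that replacing $e^{-V_\Delta}-1$ by $-V_\Delta$ costs at most $\epsilon^2\Lambda^{2d+o(1)}e^{\delta E_\Delta/2}$, which is acceptable.

Suppose that $E_\Delta>\Lambda^{1/4}$. By Lemma 5.1 and (5.5), $|\mathbb EK_\alpha|\le w_\alpha e^{Ms_\alpha}e^{\delta E_\Delta/4}$. The spare factor $e^{-\delta E_\Delta/4}$ is negligible, which proves the second bound in this case.

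Suppose that $E_\Delta\le\Lambda^{1/4}$. Rotate so that the mean subtracted in $\varphi_\alpha$ points north. We compare $\mathbb EK_\alpha$ with $G_\alpha$ at the horizontal part of $\varphi_\alpha$.

Only $\Lambda^{O(1)}$ spins are involved. Add $\gamma^{-0.05}$ times the sum of their squared differences, including those with $n'$, to the regulator in Lemma 5.1. This shows that configurations with a spin further than $\frac12\gamma^{-0.45}$ from the pole contribute negligibly. The same holds in the Gaussian integral.

On the remaining configurations, the vertical components, the Jacobians and the factors $\nu$ change the density by a factor $1+O(\Lambda^{O(1)}\gamma^{-1/2})$. The Gaussians given by $q$ and $\bar q$ differ negligibly. The vertical part of $\varphi_\alpha$ has squared norm at most $\Lambda^{O(1)}\gamma^{-2}$. So (5.6) gives
$$|\mathbb EK_\alpha-k_\alpha-\gamma\mathfrak q_\alpha(\varphi_\alpha)|\le Cw_\alpha e^{Ms_\alpha}(\sigma_\alpha^4+\gamma^{-1/4}).$$
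By (5.5), the sum of these errors is at most $\epsilon\Lambda^{-1+o(1)}(1+E_\Delta^2)$. Finally, $E_\Delta^2\le C\delta^{-2}e^{\delta E_\Delta/2}$. ∎

### 5.4 The new polymers

Expression (5.3) is proportional to
$$e^{-\gamma'A'/2}\,\mathbb E\Big[\prod_\Delta\Big(1-\sum_{x\in\Delta}\mathbf 1\{\text{stop at }x\}\Big)v_\Delta e^{-V_\Delta}\sum_{\{\alpha\}}\prod_\alpha K_\alpha\Big].$$
Expand this into products of *objects*. These are the old polymers, the factors $e^{-V_\Delta}-1$ and $v_\Delta-1$, and the stops with their minus signs.

For $v_\Delta-1$ or a stop, let $O$ be the sum of the squared differences of the spins entering $v_\Delta$ or $u_x$. Split the object according to whether $\gamma O\le\gamma^{1/5}$. We bound the pieces as follows.

- An affine combination of unit vectors satisfies $1-|u|^2=\frac12\sum c_yc_{y'}|n_y-n_{y'}|^2$. So if $\gamma O\le\gamma^{1/5}$, both $|v_\Delta-1|$ and the stopping probability are at most $\gamma^{-1/3}$, by (2.2).
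- Otherwise we bound the indicator by $e^{-\gamma^{0.15}/2}e^{\gamma^{0.95}O/2}$. This gives the object the regulator $\gamma^{-0.05}O$.
- In the latter case we also use $|v_\Delta-1|\le2^{\Lambda^{o(1)}}\exp(\gamma b\|(1-P)n\|_\Delta^2/2)$, which follows from $(1-|m_B|)^2\le1-|m_B|^2$. This adds $b\|(1-P)n\|^2_\Delta$ to the regulator.

These extra regulators have $\mathsf G$-mean $\Lambda^{O(1)}$. In any term of the expansion, (5.1) and condition 4 show that all the regulators together are at most $(1-\kappa+C\xi'^{-2})\bar q$. Thus Lemma 5.1 applies.

Give each object attached to $\Delta$, including each small $\alpha\to\Delta$, the new support $\Delta^*$. Give any other old polymer the cells within distance $2^d+10$ of it. There are at most $C(1+|Y_\alpha|/\Lambda)$ of these.

Group the objects into clusters by overlap of supports. The expectation factorises over clusters. These clusters are the new polymers, and they are compatible when their supports are disjoint. Finally, for each $\Delta$, add together the one-object clusters which appear in the second bound of Lemma 5.2. They all have support $\Delta^*$.

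The regulator of a cluster is $\mathcal R^\sharp$, where $\mathcal R$ is the sum of the regulators of its objects. To this we add $\delta E_\Delta/\gamma'$ for each factor $e^{-V_\Delta}-1$. A merged polymer has regulator $\delta E_\Delta/\gamma'$. The operation $\sharp$ is local, and it is additive over disjoint supports. So Lemma 5.1 gives condition 4, with $\kappa$ decreased by $C/\log^2\Lambda$.

For condition 5, both the exponent in Lemma 5.1 and the bound
$$\operatorname{tr}(A_1^{-1}\mathcal R^\sharp)\le\kappa_1^{-1}\mathsf G\mathcal R(\bar\psi,n')$$
are additive over objects. Hence $w'e^{Ms'}$ is at most a product of numbers, one for each object of the cluster. We may include in each number a spare factor $e^{2|Y'|}$, where $Y'$ is the object's new support. By (5.4), the number for an old polymer is then at most $Cw_\alpha e^{Ms_\alpha/2}$.

Sum these numbers over the objects whose support contains a given cell. The totals are:

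- $\epsilon\Lambda^{d+o(1)}$ for the small polymers and the factors $e^{-V_\Delta}-1$;
- negligible for the other old polymers;
- at most $\gamma^{-1/4}$ for the remaining objects.

By summation over spanning trees, clusters with two or more objects contribute at most $\epsilon^2\Lambda^{2d+o(1)}$. The merged polymers contribute $\epsilon\Lambda^{-1+o(1)}$. The total is at most $\epsilon\Lambda^{-1+o(1)}\le\epsilon^{1+a}$. Condition 3 holds by construction, and Proposition 2.3 is proved. ∎

## 6 The quantum step

In this section we prove Proposition 2.2. Put $\eta=1/100$. Choose $R$ so that $\xi=\sqrt\beta/R$ lies between $R^{\eta'}$ and $4R^{\eta'}$. Exponents in expressions $\xi^C$ depend only on $d$. We take $\eta'$ so small that these expressions are below $R^{\eta/10}$. *Negligible* now means smaller than every power of $1/R$.

*Thermal cubes* have side within a factor of two of $\sqrt\beta$. *Cells* have side $\ell$ within a factor of two of $\sqrt\beta\log^2R$, and $r=\ell/R$. Distances between cells are counted in cells. We regard $n$ as a field constant on blocks, and $P$ is averaging over blocks.

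### 6.1 Trajectories

Let $\omega_X$ be the matrix of $h_X$ on the states with one lowered spin. It is real, non-negative, and has the constants as its kernel. So $\omega=\sum\omega_X$ has symbol comparable to $|k|^2$. Shifting the contour in the Fourier integral shows that $T_t=e^{-t\omega}$ satisfies
$$|\nabla^jT_t(x)|\le C_j(1+t)^{-(d+j)/2}e^{-c|x|/\sqrt{1+t}}.\tag{6.1}$$
On the torus we use its periodisation.

A *current* is a family $I=(I_X)$ of fields, with $I_X$ supported on $X$ and of sum zero. Put $\operatorname{div}I=\sum_XI_X$. The operator $T_t$ acts on currents by convolution in the position of $X$.

A field $w$ with zero mean on each block equals $\operatorname{div}I[w]$, where $I[w]$ is obtained by summing along the coordinate directions in turn within each block. The $\ell^2$ and $\ell^\infty$ norms of $I[w]$ are at most $CR$ times those of $w$.

For $0\le t\le\beta$ define
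$$w=(1-P)T_\beta n,\qquad u_t=T_tn-\tfrac t\beta T_{\beta-t}w,\qquad v_t=u_{\beta-t}.$$
Then $u_0=n$, and $u_\beta$ is constant on blocks. We have $\dot u=-\operatorname{div}I^u$, where
$$I^u_X=\omega_Xu+j_X,\qquad j_X=\beta^{-1}(T_{\beta-t}I[w])_X+\tfrac{2t}\beta\omega_XT_{\beta-t}w.$$
Put $I^v(t)=I^u(\beta-t)$, $f=(u-v)/2$ and $\iota=-(I^u+I^v)/2$. Then $\dot f=\operatorname{div}\iota$.

We truncate all these linear functions of $n$ by dropping differences $n_{B'}-n_B$ with $B'$ further than $\ell/4$ from the block $B$ in question. The statements about $u_0$ and $u_\beta$ remain exact. By (6.1), the other identities acquire negligible errors, which we do not display.

Put
$$a_X=\tfrac S2\,v\cdot\omega_Xu,\qquad a_x=\tfrac S4\big[(v_x-n_x)\cdot\dot u_x-(u_x-n_x)\cdot\dot v_x\big].$$
Assign each $X$ to the cell containing its first corner. Define gradient forms
$$\mathcal A_\Delta=\int_0^\beta\Big(\sum_{X\in\Delta}a_X+\sum_{x\in\Delta}a_x\Big)dt,\qquad\mathcal A^+_\Delta=\frac S2\int_0^\beta\sum_{X\in\Delta}\omega_X(T_{t/2}n)\,dt,$$
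$$F_\Delta=\int_0^\beta\sum_{X\in\Delta}\big(|j_X|^2+|\nabla T_tw|_X^2\big)dt,$$
$$E_\Delta=R^d\sum_{B\sim B'}|n_B-n_{B'}|^2+\sum_{x\in\Delta}|f_0(x)|^2+\int_0^\beta\sum_{X\in\Delta}\big(|\nabla f|_X^2+|\iota_X|^2\big)dt.$$
The first sum in $E_\Delta$ is over adjacent blocks within 10 cells of $\Delta$. A set of cells as a subscript denotes a sum over that set.

Let $\mathcal A=\mathcal A_{\mathbb T}$. Integration by parts in time, together with $\langle n,w\rangle=0$, gives
$$\mathcal A=\mathcal A^+_{\mathbb T}+\frac S2\int_0^\beta(1-t/\beta)\langle T_tw,\operatorname{div}j\rangle dt,\qquad\mathcal A^+_{\mathbb T}=\frac S2\langle n,(1-T_\beta)n\rangle.\tag{6.2}$$
The part of the integral belonging to $\Delta$ is at most $CF_\Delta$ in modulus.

The Poincaré inequality on blocks gives
$$F_{\mathbb T}\le C\|w\|^2\le C\xi^{-2}\langle n,\beta\omega T_{2\beta}n\rangle.$$
By Fourier transform, $\mathcal A=\gamma A/2$ with $\gamma=SR^d$, where $A$ satisfies condition 2 for a constant $\lambda_0$. We also obtain
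$$F_{\mathbb T}\le C\xi^{-2}\mathcal A,\qquad E_{\mathbb T}\le C\mathcal A,\qquad\operatorname{tr}(\mathcal A^{-1}\xi F_\Delta)\le1,\qquad\operatorname{tr}\big(\mathcal A^{-1}(E_\Delta+\mathcal A^+_\Delta)\big)\le\xi^C.\tag{6.3}$$
For the third bound, restricting to fields constant on blocks can only decrease a relative trace. So the total relative trace of $F_{\mathbb T}$ is at most $C\xi^{-2}|\mathbb T|\beta^{-d/2}$, and it is shared equally between the cells.

### 6.2 The expansion

For $e\in\mathbb R^3$, let $e^\perp$ be its part orthogonal to $n_x$, and put
$$\Sigma_x^\mp(e)=\tfrac12\big(e^\perp\mp i\,n_x\times e\big)\cdot\mathbf S_x.$$
These lower and raise $n_x\cdot\mathbf S_x$. Define the moving frame
$$g_x=\exp\big(\Sigma^-_x(u_x)-\Sigma^+_x(v_x)\big),\qquad G=\bigotimes_xg_x.$$
With $\Theta_{X,x}=\Sigma_x^-(I^u_{X,x})+\Sigma_x^+(I^v_{X,x})$, put
$$\mathcal L_X=G^{-1}h_XG-\sum_{x\in X}\Theta_{X,x}-a_X,\qquad\mathcal L_x=g_x^{-1}\dot g_x+\sum_{X\ni x}\Theta_{X,x}-a_x.$$
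For a union of cells $U$, let $\mathcal U_U$ be the propagator from $0$ to $\beta$ of
$$\dot\phi=-\Big(\sum_{X\subset U}\mathcal L_X+\sum_{x\in U}\mathcal L_x\Big)\phi.$$
Then $e^{-\beta H}=e^{-\mathcal A}G(\beta)\mathcal U_{\mathbb T}G(0)^{-1}$.

The operators $G(0)^{-1}$ and $G(\beta)^*$ are exponentials of raising operators with coefficients constant on blocks. They therefore act trivially on the range of every $\bigotimes\Pi_{k_B}(n_B)$. This is the reason for the correction $w$.

Call a block *heavy* if $k_B>R^{d/2+\eta}$. Call a thermal cube *excited* if some block in it has $k_B\ge1$. A *label* specifies the set $\mathcal E$ of excited cubes, the heavy blocks, and their values $k_B$. Put $\mathcal K=\sum_{B\text{ heavy}}k_B^2/R^d$.

Let $K$ be the sum of
$$\bigotimes_{B\subset U}\frac{2J-2k_B+1}{2J+1}\Pi_{k_B}(n_B)$$
over all $(k_B)$ consistent with the label. Then $0\le K\le1$. Put $\mathcal T_U=K^{1/2}\mathcal U_UK^{1/2}$.

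A cell is *bad* if $E_\Delta>R^\eta$ or it contains a heavy block, and *good* otherwise. Let $m$ be a large power of $\xi$, fixed in Section 6.4. Let $Z_U$ be the sum of $\operatorname{Tr}\mathcal T_U$ over those labels for which $U$ contains every cell within distance $m$ of a bad cell of $U$. Put $Z_\emptyset=1$.

The density of $n$ is proportional to $e^{-\mathcal A}Z_{\mathbb T}$, and $Z_U$ factorises over the components of $U$. Möbius inversion therefore writes $Z_{\mathbb T}$ as a polymer sum over connected sets $Y$, compatible when they do not touch, with activities
$$\sum_{U\subset Y}(-1)^{|Y\setminus U|}Z_U.$$
Split this activity according to the set $\mathcal B$ of bad cells in $Y$. Our polymers are the pairs $(Y,\mathcal B)$. The support is $Y$ enlarged by 11 cells.

The generator at time $\beta-t$ is the adjoint of that at time $t$, so the activities are real. They are invariant under rotations. Time reversal sends $\Sigma^\pm$ for $(n,e)$ to $\Sigma^\pm$ for $(-n,-e)$, so they are also invariant under $n\mapsto-n$. Thus condition 3 holds.

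To bound the activities we use one fact repeatedly. If the Hermitian part of a generator is at least $-c(t)$, then its propagator has norm at most $\exp\int c(t)dt$. We call this integral the *cost*.

### 6.3 Good cells

Put
$$t_*=\min(t,\beta-t),\qquad\theta=R^{-d/2+\eta},\qquad\delta=\theta(1+t_*)^{-1/2}.$$
Let $\Delta$ be good, and rotate so that one of its blocks has $n=e_3$. Within 3 cells of $\Delta$, (6.1) gives
$$|n-e_3|,\ |u-e_3|\le\theta,\qquad|\nabla u|,\ |I^u|\le\delta,\qquad|\dot u|\le\theta/(1+t_*),$$
and the same for $v$. The third components obey these bounds with an extra factor $\theta$.

Conjugate each spin by the minimal rotation taking $e_3$ to $n_x$. We call this the *chart* of $\Delta$. In the chart, $N_x:=S-n_x\cdot\mathbf S_x$ becomes $S-S_x^3$. The *vacuum* is the state in which all $N_x$ vanish. Write $\mathsf d=h_X^{1/2}$ and $N=\sum_{x\in X}N_x$, or $N=N_x$ for a one-site term.

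**Lemma 6.1.** *In the chart, and after subtracting imaginary scalars with zero time integral, $\mathcal L_X=h_X+V_X$ and $\mathcal L_x=V_x$. Each $V$ is a bounded number of terms of the following types and their adjoints:*
$$\mathsf d\,O(\delta)N^{1/2},\qquad O(\delta^2)N^{1/2},\qquad\mathsf d\,O\big(\theta^2+|j_X(t)|+|j_X(\beta-t)|\big),\qquad O(\theta^2\delta).$$

*Proof.* Let $z=(u^1+iu^2)/2$ and $z'=(v^1+iv^2)/2$, and put $Y=\sum_{x\in X}(z_xS_x^--\bar z'_xS_x^+)$. On $X$, the frame composed with the chart rotation is $e^Y+O(\theta^2)$.

Since $\mathsf d$ is rotation-invariant, $[\mathsf d,Y]=O(\delta)$. The frame conjugates $\mathsf d$ to $\mathsf d+[\mathsf d,Y]+O(\theta^2)$. Squaring gives
$$h_X+[h_X,Y]+[\mathsf d,Y]^2$$
plus terms of the last two types. Here we used $\theta^2\le\delta$, which holds because $d\ge3$.

Let $\Pi$ project on $\ker h_X$. If $e$ has sum zero on $X$, then $\Pi\sum e_xS_x^\pm\Pi=0$. An operator $O$ with $\Pi O\Pi=0$ can be written $\mathsf dO_1+O_2\mathsf d$, with comparable norms. So the $j$ part of $\sum_x\Theta_{X,x}$ is of the last two types.

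Up to $O(\theta^2\delta)$, the rest of $\sum_x\Theta_{X,x}$ is
$$\sum_x\big((\omega_Xz)_xS_x^-+\overline{(\omega_Xz')_x}S_x^+\big).$$
Subtracting this from $[h_X,Y]$ leaves an operator $O$ of norm $O(\delta)$ with $\Pi O\Pi=0$. Both $O$ and $O^*$ annihilate the vacuum, so $O$ is of the first type.

The vacuum expectation of $[\mathsf d,Y]^2$ is $2S\bar z'\cdot\omega_Xz$. Its real part is $a_X+O(\theta^2\delta)$, and its imaginary part is odd under $t\mapsto\beta-t$. After subtracting it, what remains is of the second type.

For one site, put $y=\log g_x$. Then
$$g_x^{-1}\dot g_x=\dot y-\tfrac12[y,\dot y]+O(\theta^2\delta).$$
The term $\dot y$ cancels $\sum_X\Theta_{X,x}$. The commutator term is $O(\delta^2)$. Its vacuum expectation has real part $a_x+O(\theta^2\delta)$ and an odd imaginary part. ∎

To control these terms we conjugate by the *number weight* $\exp\sum_x\lambda_x(t)N_x$, where
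$$\lambda_x(t)=R^{8\eta}\int_t^\beta\delta(s)^2ds+c_0(1-t/2\beta)\phi_x^2.$$
Here $c_0$ is small, and $\phi$ is $\beta^{-1/2}$-Lipschitz with $0\le\phi\le\log\log R$. The conjugation adds $\sum\mu_xN_x$ to the generator, where $\mu=-\dot\lambda$.

We always take $\phi=0$ on excited cubes. The first part of $\lambda$ is at most $R^{-d+11\eta}$. On the range of $K$ we have $\sum_{x\in B}N_x=k_B$. So the weight costs at most $1$ per good cell at time $0$, and nothing at time $\beta$.

**Lemma 6.2.** *After this conjugation, each term on good cells has Hermitian part at least $\frac12h_X-\varepsilon\sum_{x\in X}\mu_xN_x$ minus a scalar, with $h_X$ omitted for one-site terms. Here $\varepsilon$ is so small that at most half of $\sum\mu_xN_x$ is used in total. The cost is at most $1+C\xi F_\Delta$ per cell. If $\phi=0$, this remains true when each $V$ is multiplied by a complex number of modulus at most $\xi^{1/2}$.*

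*Proof.* First let $\phi=0$. The weight commutes with $h_X$. Apply the Cauchy–Schwarz inequality to the terms of Lemma 6.1, using $\mu=R^{8\eta}\delta^2$. The first type is absorbed. The others leave a scalar of size
$$C\xi\big(R^{-8\eta}\delta^2+\theta^4+\theta^2\delta+|j|^2\big).$$
Summed over a cell and integrated in time, this is at most
$$\xi^C\big(R^{-6\eta}+R^{2-d+4\eta}+R^{1-d/2+3\eta}\big)+C\xi F_\Delta.$$

For general $\phi$, the conjugation multiplies the error bounds by $R^{o(1)}$. It changes $\mathsf d$ by an operator of norm $O(|\nabla\lambda|)$ which annihilates the vacuum on both sides. We have $|\nabla\lambda|_X^2\le Cc_0\max_X\mu$. Also $N_x\le C(N_y+h_X)$ for $x,y\in X$, by comparison of kernels. So the new terms are absorbed if $c_0$ is small. ∎

### 6.4 Bad cells

Fix $U\subset Y$ and a label contributing to $Z_U$. Let $D_j$ be the set of cells within distance $j$ of a bad cell of $U$. Let $\partial D_j$ be the cells whose distance from those bad cells differs from $j$ by at most 10.

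Choose $j\in[20,m-20]$ to minimise $E_{\partial D_j}$, and write $D=D_j$. The cells of $\partial D$ are good, and $E_{\partial D}\le CE_{D_m}/m$. We fix $m$ so that every error $\xi^CE_{\partial D}$ below is at most $\xi^{-1}E_{D_m}$.

We shall use the following observation. Suppose two families of local gradient forms, indexed by cells and with coefficients at most $\xi^CR^d$, have the same total. Write each form as a combination of terms $|n_B-n_{B'}|^2$. The coefficients cancel away from $\partial D$, so the two sums over $D$ differ by at most $\xi^CE_{\partial D}$.

Use the number weight only outside $D$, with $\phi=0$ within distance $\sqrt\beta$ of $D$. For $\sigma$ equal to zero or to a small constant, put
$$\Xi(\sigma)=(1-2\sigma)\mathcal A_D^++C\sigma^{3/2}E_D+C\sigma^{1/2}\mathcal K+\xi^{-1}E_{D_m}+C\xi F_Y+C|Y|.$$

**Lemma 6.3.** *There is a change of frame on $D$ after which the terms meeting $D$ have Hermitian part at least $\frac12\sum_{X\subset D}h_X$ minus a scalar. The total cost, including that of Lemma 6.2 and of the factors at times $0$ and $\beta$, is at most $\Xi(\sigma)$.*

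*Proof.* Let $\sigma_X=\sigma$ if $X$ is more than 3 cells from $D^c$, and $\sigma_X=1$ otherwise. Define
$$y_t=\frac12\int_t^{\beta-t}T_s\Big(\sum_X\sigma_X\omega_Xn\Big)ds,\qquad\tilde f_t=y_t-\Big[\big(1-\tfrac t\beta\big)T_t-\tfrac t\beta T_{\beta-t}\Big](1-P)y_0.$$
Drop the contributions of those $X$ further than $\ell$ from the block in question. The field $\tilde f_0=-\tilde f_\beta$ is constant on blocks. Differentiating, and using $I[(1-P)y_0]$, gives a current $\tilde\iota$ with $\dot{\tilde f}=\operatorname{div}\tilde\iota$.

Next to $D^c$, the pair $(\tilde f,\tilde\iota)$ equals $(f,\iota)$. On $D\setminus\partial D$ it equals $\sigma(f,\iota)$. On a cell of $\partial D$, put $\theta_\Delta=\xi^C(E_\Delta/R^d)^{1/2}$. The current $\omega_Xn$ lives on the faces of blocks, so (6.1) gives
$$|\tilde f|\le\theta_\Delta,\qquad|\nabla\tilde f|+|\tilde\iota|\le\theta_\Delta(1+t_*)^{-1/2}.\tag{6.4}$$
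In particular $\tilde f$ is bounded on $D$. On $D$ we replace $g_x$ by $\tilde g_x=e^{\tilde f_x\cdot\mathbf S_x}$.

*Terms inside $D$.* The new frame conjugates $\mathsf d$ to $\mathsf d+O(|\nabla\tilde f|_X)$. We have $\tilde g_x^{-1}\dot{\tilde g}_x=(\mathsf M(\tilde f_x)\dot{\tilde f}_x)\cdot\mathbf S_x$ for a smooth matrix function $\mathsf M$. Assign to $X$ the part of this coming from $\tilde\iota_X$.

Up to $O(|\nabla\tilde f|_X|\tilde\iota_X|)$, this part has coefficients of sum zero, so its compression to $\ker h_X$ vanishes. The term of $X$ therefore has Hermitian part at least
$$\tfrac12h_X-C\big(|\nabla\tilde f|_X^2+|\tilde\iota_X|^2\big).$$
The cost is at most $C\sigma^2E_D+\xi^CE_{\partial D}$.

*Terms meeting both $D$ and $D^c$.* For $x\notin D$, the frame $g_x$ is $e^{f_x\cdot\mathbf S_x}$ times a unitary, up to $O(\theta_\Delta^2)$. That unitary is $1+O(\theta_\Delta)$. The Hermitian part of $-\Theta_{X,x}$ is $\iota_{X,x}^\perp\cdot\mathbf S_x$.

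So the previous argument applies, with a further error $O(\theta_\Delta^2(1+t_*)^{-1/2})$. There are $O(\ell^{d-1})$ such terms per cell, so they cost at most $\xi^CE_{\partial D}$. The number weight changes $\mathsf d$ by $O(R^{-d+11\eta})$ and the linear terms by $O(R^{-d+11\eta}\delta)$. This costs $o(1)$ per cell.

*Scalars.* By (6.2) and the observation above, the scalars $a_X$ and $a_x$ cost at most $\mathcal A_D^++CF_D+\xi^CE_{\partial D}$.

*The factors at the two ends.* On the range of $\Pi_k(n_B)$, the squared norm of $e^{-\tilde f_0\cdot\mathbf S_B}$ is
$$\Big(\cosh|\tilde f_0|-\frac{\tilde f_0\cdot n_B}{|\tilde f_0|}\sinh|\tilde f_0|\Big)^{2(J-k)}\le\exp\big((J-k)(-2\tilde f_0\cdot n_B+C|\tilde f_0|^2)\big).$$
The two ends together give this factor.

For unit vectors, $(n_{B'}-n_B)\cdot n_B=-\frac12|n_{B'}-n_B|^2$. So $\tilde f_0\cdot n_B$ is the value of a local gradient form. The forms $2Jf_0\cdot n_B$ have total $2\mathcal A^+_{\mathbb T}$. Hence the terms proportional to $J$ give at most
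$$-2\sigma\mathcal A_D^++C\sigma^2E_D+\xi^CE_{\partial D}.$$

For blocks which are not heavy, the terms $2k\tilde f_0\cdot n_B$ sum to at most $\sigma R^{-1}E_D+E_{\partial D}$. For heavy blocks we use
$$2k\sigma|f_0|\le\sigma^{1/2}k^2/R^d+\sigma^{3/2}R^d|f_0|^2.\qquad∎$$

When $\sigma=0$, the generator near each heavy block is $\sum h_X$ up to scalars. Choose heavy blocks at mutual distance at least $3R$ which carry a fixed fraction of $\mathcal K$. Applying Lemma A.3 to each of them lowers the cost to $\Xi(0)-c\mathcal K$.

### 6.5 Small factors

Fix $(Y,\mathcal B)$, $n$ and a label. Call an excited cube *free* if it is more than $m+5$ cells from $\mathcal B$. Its *region* is the concentric cube of five times its side. Call a cell of $Y$ *free* if it is more than $m+10$ cells from $\mathcal B$ and more than 3 cells from every excited cube. Its region is the union of the cells which touch it, including itself.

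Select $\nu$ free cubes and cells whose regions do not touch, with
$$\nu\ge c_d(|Y|+|\mathcal E|)-\xi^C|\mathcal B|,\tag{6.5}$$
where $c_d$ depends only on $d$.

Fix the part of $U$ outside the selected cells. Let $\mathcal T$ be the alternating sum of $\mathcal T_U$ over the presence or absence of the selected cells. An absent cell carries the projection on its vacuum. The set $D$ is the same in all these terms.

**Lemma 6.4.** $\ \|\mathcal T\|\le(C\xi^{-1/2})^\nu\min\big(e^{\Xi(\sigma)},\,e^{\Xi(0)-c\mathcal K}\big).$

*Proof.* Take $\phi=0$. Use a single chart in each region, and multiply the terms $V$ contained in the $i$th region by a parameter $\zeta_i$. Write the value at $\zeta_i=1$ as the value at $0$ plus a difference. For a selected cell, do this separately when it is present and when it is absent.

By Lemma 6.2, Cauchy's formula on $|\zeta_i|=\xi^{1/2}$ gains a factor $C\xi^{-1/2}$ for each difference. It remains to gain as much from each region with $\zeta_i=0$.

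In such a region the generator is $\sum h_X+\mu\sum N_x$. We insert in the norm the weight $\mathsf W$ of Lemma A.2, supported well inside the region. It commutes with the number weight and with all terms not contained in the region. By Lemma A.2, it can be inserted in all these regions at once, with no extra cost.

*Excited cube $Q$.* Take $\varphi=c\sqrt t\,\chi$, where $\chi$ is a $C\beta^{-1/2}$-Lipschitz cutoff equal to one on $Q$. Then $\mathsf W(0)=1$ and $\mathsf W(\beta)^2\ge c\beta H_Q$. By (2.1), the latter is at least $c\xi^2$ times the projection on $Q$ being excited. The final factor $K^{1/2}$ therefore gains $C/\xi$.

*Cell $\Delta$.* Take
$$\varphi_X=e^{-t/\beta}\sqrt\beta\Big(\exp\big(c\beta^{-1/2}(\ell/2-\operatorname{dist}(X,\Delta))_+\big)-1\Big),$$
with the distance in lattice units. Then $|\nabla\varphi|^2\le Cc^2(1+\varphi^2/\beta)$ and $\partial_t\varphi^2=-2\varphi^2/\beta$, so Lemma A.2 applies. The initial state is the vacuum on the region, where $\mathsf W(0)$ acts as the identity.

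By Duhamel's formula, the difference between presence and absence is an integral over one insertion of the terms $h_X$ which meet $\Delta$. We keep $\mathsf W$ until the time of insertion and then drop it. For these $X$, the norm $\|h_X\mathsf W^{-1}\|\le C/\varphi_X$ is negligible. This outweighs the number of terms and the time integral. ∎

### 6.6 Singular values

**Lemma 6.5.** *For each fixed $\varepsilon>0$ and all large $\beta$, the singular values $\mathsf s_i$ of $\mathcal T$ satisfy*
$$\sum_i\mathsf s_i^{1/2}\le2^\nu R^{\varepsilon|\mathcal E|}\exp\big(\tfrac12\Xi(0)+C|Y|+\xi^C|\mathcal B|\big).$$

*Proof.* The left side is subadditive, so it suffices to treat each $\mathcal T_U$. Take $\sigma=0$ and
$$\phi_x=\min\big\{(\beta^{-1/2}\operatorname{dist}(x,\mathcal E\cup D)-1)_+,\ \log\log R\big\}.$$
Tile the cells by cubes $\mathcal Q$ made of $m_0^d$ thermal cubes, where $m_0$ is a large constant. By Lemmas 6.2 and 6.3, the Hermitian part of the generator is at least a scalar plus
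$$\mathcal H=\sum_{\mathcal Q}\Big(\tfrac12H_{\mathcal Q}+\frac{c_0}{4\beta}\sum_{x\in\mathcal Q}\phi_x^2N_x\Big).$$
Outside $D$, each $H_{\mathcal Q}$ is taken in the chart of its cell.

Apply the norm bound to each antisymmetric power of the propagator. This shows that the logarithms of its singular values are weakly majorised by the eigenvalues of $-\beta\mathcal H$, up to the cost. So it suffices to bound $\operatorname{Tr}e^{-\beta\mathcal H/2}$, which is a product over $\mathcal Q$. We use Lemma A.1, in three cases.

1. *$\phi=\log\log R$ on all of $\mathcal Q$.* These factors have product at most $2$ in each cell.
2. *Otherwise, if $\phi\ge1$ on some thermal cube $Q\subset\mathcal Q$.* From $N_x\le C(N_y+p_{xy})$ and (2.1), we get $\sum_{\mathcal Q}N_x\le C(m_0)(\sum_QN_x+\beta H_{\mathcal Q})$. So the factor is at most $C(m_0)$. Away from $D$ there are at most $(\log\log R)^C$ such $\mathcal Q$ per excited cube.
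3. *All remaining $\mathcal Q$.* The factor is at most $C(m_0)\beta^{d/2}$. Unless $\mathcal Q$ is close to $D$, there are at least $cm_0^d$ excited cubes within distance $C\sqrt\beta$ of it.

The cubes in or close to $D$ contribute at most $e^{\xi^C|\mathcal B|}$. The others in cases 2 and 3 contribute at most $R^{(Cm_0^{-d}+o(1))|\mathcal E|}$. Now take $m_0$ large. ∎

### 6.7 Proof of Proposition 2.2

We use $|\operatorname{Tr}\mathcal T|\le\|\mathcal T\|^{1/2}\sum\mathsf s_i^{1/2}$ and the geometric mean of the two bounds in Lemma 6.4. The resulting exponent is
$$\tfrac14\Xi(\sigma)+\tfrac34\Xi(0)-\tfrac c4\mathcal K.$$
Fix $\sigma$ small enough that the coefficient of $\mathcal K$ is negative. Choose $\varepsilon$ in Lemma 6.5 much smaller than $c_d\eta'$.

Let $Y'$ be the set of cells of $Y$ within distance $m$ of $\mathcal B$. By (6.5), for some $c_1>0$ depending only on $d$,
$$|\operatorname{Tr}\mathcal T|\le\xi^{-c_1(|Y|+|\mathcal E|)}e^{\xi^C|\mathcal B|-c\mathcal K}e^{\mathcal F},\qquad\mathcal F=(1-\tfrac\sigma2)\mathcal A^+_{Y'}+C\sigma^{3/2}E_{Y'}+C\xi F_Y.$$

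A bad cell with $E_\Delta>R^\eta$ gains a factor $e^{-\sigma^{3/2}R^\eta}$ if we increase the constant in $\mathcal F$. Any other bad cell contains a heavy block, which contributes at least $R^{2\eta}$ to $\mathcal K$.

There are at most $2^{|Y|}$ choices of $U$. The sum over $\mathcal E$ is also at most $2^{|Y|}$, since a cell contains only $O(\log^{2d}R)$ thermal cubes. The sum over heavy blocks and their values $k_B$ is absorbed by $e^{-c\mathcal K/2}$. We conclude that
$$|K_{(Y,\mathcal B)}|\le\xi^{-c_1|Y|/2}e^{-R^{\eta/2}|\mathcal B|}e^{\mathcal F}.$$

We take $2\mathcal F/\gamma$ as the regulator. For a compatible family, (6.2) and (6.3) give
$$\sum\mathcal F\le\big(1-\sigma/2+C\sigma^{3/2}+C/\xi\big)\mathcal A\le(1-\sigma/4)\mathcal A$$
if $\sigma$ is small. This is condition 4, with $\kappa_0=\sigma/4$.

By (6.3), $s_{(Y,\mathcal B)}\le C|Y|+\xi^C|\mathcal B|$. So for any fixed $M$, the sum in condition 5 is at most $\xi^{-c_1/4}$ for large $\beta$. Define $\Lambda$ by $\Lambda^{2d+1}=\xi^{c_1/4}$.

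Then $r\le\Lambda^{p_1}$ with $p_1$ depending only on $d$, and $r/\xi=O(\log^2R)$. Taking $\eta'$ small gives $\gamma\ge\Lambda^{p_2}$, and $\gamma\le\Lambda^{p_3}$ for large $p_3$. This proves condition 1 and the proposition. ∎

## Appendix A Three operator estimates

**Lemma A.1.** *Let $Q$ be a dyadic cube with side comparable to $\sqrt\beta$, and let $N=\sum_{x\in Q}(S-S^3_x)$. For each $c_2>0$ there is $C$, depending also on the comparison constants, such that for large $\beta$ and all $\lambda>0$,*
$$\operatorname{Tr}e^{-c_2\beta H_Q-\lambda N}\le(1-e^{-\lambda})^{-C},\qquad\operatorname{Tr}e^{-c_2\beta H_Q}\le C\beta^{d/2}.$$

*Proof.* Consider a cube of side $s$. Represent each spin as the symmetric product of $2S$ spins $\frac12$. On $\{N=k\}$, the operator $-\sum_ep_e$ is then a restriction of the generator of a symmetric exclusion process with $k$ particles on $2Ss^d$ slots.

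At time $s^2$, each slot is occupied with probability at most $Ck/s^d$. By Liggett's inequality [15, Chapter VIII], for a deterministic initial state the probability that given slots are all occupied is at most the product of their occupation probabilities. Hence
$$\operatorname{Tr}_{N=k}e^{-s^2\sum p_e}\le\binom{2Ss^d}k(Ck/s^d)^k\le C^k.$$

If $t/s^2$ is a large enough constant, (2.1) now shows that the trace of $e^{-tH}$ on highest-weight vectors with $N=k$ is at most $2^{-k}$. Summing over multiplets gives $\operatorname{Tr}e^{-tH-\lambda N}\le(1-e^{-\lambda})^{-2}$. Splitting $Q$ into boundedly many such cubes proves the first bound.

For the second, each multiplet has dimension at most $C\beta^{d/2}$. On highest-weight vectors $N\le C\beta H_Q$, by (2.1), so the first bound applies. ∎

**Lemma A.2.** *Let $H'=\sum h_X$ and $\mathsf W^2=1+\sum\varphi_X(t)^2h_X$, with both sums over the same arbitrary family of cubes. Let $|\nabla\varphi|_X$ be the largest $|\varphi_X-\varphi_{X'}|$ over $X'$ meeting $X$. There is $C_1$ such that, if $\partial_t\varphi_X^2+C_1|\nabla\varphi|_X^2\le2$ for all $X$, then*
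$$\partial_t\mathsf W^2\le H'\mathsf W^2+\mathsf W^2H'.$$

*Proof.* The right side equals
$$2H'+2\Big(\sum_X\varphi_Xh_X\Big)^2+\sum_{X,X'}(\varphi_X-\varphi_{X'})^2h_Xh_{X'}.$$
For disjoint cubes, $h_Xh_{X'}\ge0$. For the others, $h_Xh_{X'}+h_{X'}h_X\ge-C(h_X+h_{X'})$. ∎

**Lemma A.3.** *Suppose that the only non-scalar terms of a generator which meet the tripled block $3B$ are the operators $h_X$, and that the initial state has $k_B=k$. Then these terms can be given cost $-ck^2/R^d$.*

*Proof.* Let $0\le\chi\le1$ be $C/R$-Lipschitz, equal to one on $B$ and supported in $3B$. Put
$$\mathcal M=R^{-d}\sum_{x\ne y}\chi_x\chi_yp_{xy}.$$
By (2.1), $\mathcal N_B\le\mathcal M\le CR^2H_{3B}$.

Suppose that $O$ is a sum of terms on at most $j$ sites each, with norms summing to $b$. Then $\operatorname{ad}_{\mathcal M}^iO$ has norm at most $bC^ij(j+1)\cdots(j+i-1)$. So commutator series converge for small $\lambda$.

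In $[\mathcal M,h_X^{1/2}]$, rotation invariance lets us subtract a constant from $\chi$ on $X$ in the terms joining $X$ to its complement. This commutator therefore has $b=O(1/R)$. We obtain
$$e^{-\lambda\mathcal M}h_X^{1/2}e^{\lambda\mathcal M}=h_X^{1/2}+O(\lambda/R),\qquad e^{-\lambda\mathcal M}\mathcal N_Be^{\lambda\mathcal M}=\mathcal N_B+O(\lambda R^d).$$

Differentiating in $\lambda$, and using the second estimate and $\mathcal M\ge\mathcal N_B$, gives
$$\|e^{-\lambda\mathcal M}e^{\lambda\mathcal N_B}\|\le e^{C\lambda^2R^d}.$$
So $e^{-\lambda\mathcal M}$ has norm at most $e^{-\lambda Sk+C\lambda^2R^d}$ on the initial state.

Now conjugate the evolution by $\exp(-\lambda(1-t/R^2)_+\mathcal M)$. Its time derivative contributes at least $-C\lambda H_{3B}$. By the first estimate, the remaining cost is at most $C\lambda^2R^{-2}\cdot R^d\cdot R^2$. The total is $-\lambda Sk+C\lambda^2R^d$. Take $\lambda=ck/R^d$. ∎

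## References

1. S. Adams, S. Buchholz, R. Kotecký, S. Müller, *Cauchy–Born rule from microscopic models with non-convex potentials*, arXiv:1910.13564.
2. T. Balaban, *A low temperature expansion for classical N-vector models. I*, Commun. Math. Phys. 167 (1995); *The large field renormalization operation for classical N-vector models*, Commun. Math. Phys. 198 (1998).
3. T. Balaban, J. Feldman, H. Knörrer, E. Trubowitz, *Complex bosonic many-body models: overview of the small field parabolic flow*, Ann. Henri Poincaré 18 (2017).
4. J. E. Björnberg, *The free energy in a class of quantum spin systems and interchange processes*, J. Math. Phys. 57 (2016).
5. J. E. Björnberg, J. Fröhlich, D. Ueltschi, *Quantum spins and random loops on the complete graph*, Commun. Math. Phys. 375 (2020).
6. O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer, 1997.
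7. D. Brydges, H.-T. Yau, *Grad φ perturbations of massless Gaussian fields*, Commun. Math. Phys. 129 (1990).
8. M. Correggi, A. Giuliani, R. Seiringer, *Validity of the spin-wave approximation for the free energy of the Heisenberg ferromagnet*, Commun. Math. Phys. 339 (2015).
9. E. B. Davies, *Explicit constants for Gaussian upper bounds on heat kernels*, Amer. J. Math. 109 (1987).
10. F. J. Dyson, E. H. Lieb, B. Simon, *Phase transitions in quantum spin systems with isotropic and nonisotropic interactions*, J. Stat. Phys. 18 (1978).
11. J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Commun. Math. Phys. 50 (1976).
12. K. Gawędzki, A. Kupiainen, *Massless lattice $\phi^4_4$ theory: rigorous control of a renormalizable asymptotically free model*, Commun. Math. Phys. 99 (1985).
13. R. Kotecký, D. Preiss, *Cluster expansion for abstract polymer models*, Commun. Math. Phys. 103 (1986).
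14. E. H. Lieb, *The classical limit of quantum spin systems*, Commun. Math. Phys. 31 (1973).
15. T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.
16. N. D. Mermin, H. Wagner, *Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models*, Phys. Rev. Lett. 17 (1966).
17. OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint, github.com/openai/math (2026).
18. OpenAI, *Bloch's law for finite-range Heisenberg ferromagnets in three dimensions*, preprint, ibid. (2026).
19. OpenAI, *The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet*, preprint, ibid. (2026).
20. K. Ryan, *On a class of orthogonal-invariant quantum spin systems on the complete graph*, arXiv:2011.07007.
21. B. Tóth, *Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet*, Lett. Math. Phys. 28 (1993).
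22. D. Ueltschi, *Ferromagnetism, antiferromagnetism, and the curious nematic phase of S=1 quantum spin systems*, Phys. Rev. E 91 (2015).
23. D. A. Yarotsky, *Ground states in relatively bounded quantum perturbations of classical lattice systems*, Commun. Math. Phys. 261 (2006).
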